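\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hh}{\mathcal{H}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Singular sets for Hessian equations]
{Singular sets and optimal Sobolev regularity for Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35J60, 35B65, 35D40, 35J96}
\keywords{Hessian equations, viscosity solutions, partial regularity,
singular set, second derivative estimates}

\begin{abstract}
We study admissible viscosity solutions of the $k$-Hessian equation in $\R^n$,
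$2\le k\le n$, with positive $C^{1,1}$ right hand side. We prove that they are
classical outside a closed set of zero $(n-1)$-dimensional measure, and that
their second derivatives are locally in $L\log L$. A nonempty singular set has
positive $(n-k+1)$-dimensional measure, and a solution in $W^{2,k(k-1)/2}$ has
no singular points. For $k\ge3$ both dimensions and both Sobolev exponents are
optimal.
\end{abstract}

\maketitle

\section{Introduction}\label{S1}

This paper concerns the interior regularity of weak solutions of Hessian
equations. For augmented Hessian equations
\begin{equation}\label{aug}
F(D^2u-A(\cdot,u,Du))=B(\cdot,u,Du),
\end{equation}
Jiang and Trudinger \cite{JT3} solved oblique boundary value problems in smooth
domains with no convexity, the boundary condition being taken in the viscosity
sense. In the nondegenerate case their solutions are classical in the interior.
This rests on the strict regularity of $A$, a strict convexity condition in the
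gradient variables which yields a purely local second derivative estimate
\cite{JT1}. The basic example $A=0$ is regular but not strictly regular, and for
it the local estimate is false. Indeed, by examples of Pogorelov \cite{Pog} and
Urbas \cite{U90}, the $k$-Hessian equation
\begin{equation}\label{eq}
S_k(D^2u)=f\quad\text{in }\Omega
\end{equation}
has singular solutions with smooth positive $f$ whenever $3\le k\le n$. Here
$\Omega$ is a domain in $\R^n$, and $S_k(X)$ is the $k$-th elementary symmetric
function of the eigenvalues of the symmetric matrix $X$.

Three questions then arise. How large, and how small, can the singular set be?
Does a weak solution have integrable second derivatives? How much integrability
forces it to be classical? The answers are known for the Monge--Amp\`ere
equation, $k=n$, where they depend on convexity and affine invariance, and
recently also for $k=2$. We answer all three for every $k$.

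Let $\Gamma_k$ be the open convex cone of symmetric matrices with
$S_1,\dots,S_k>0$. A function $u\in C^0(\Omega)$ is \emph{admissible} if
$D^2\phi(x)\in\bar\Gamma_k$ whenever $\phi\in C^2$ and $u-\phi$ has a local
maximum at $x$. It is an \emph{admissible viscosity solution} of \eqref{eq} if,
in addition, $S_k(D^2\phi)\ge f$ at every such maximum, and
$S_k(D^2\phi)\le f$ at every local minimum of $u-\phi$ at which
$D^2\phi\in\Gamma_k$. The \emph{singular set} $\Sigma$ of $u$ is the complement
in $\Omega$ of the largest open set on which $u$ is $C^2$. If $f$ is positive
and $C^{1,1}$, linear theory shows that $u\in C^{3,\alpha}(\Omega\setminus\Sigma)$
for all $\alpha<1$, and that $u$ is smooth there when $f$ is smooth. We write
$\Hh^s$ for $s$-dimensional Hausdorff measure, and throughout we set
\begin{equation}\label{mq}
m=n-k+1,\qquad q=\frac{k(k-1)}2 .
\end{equation}

\begin{Theorem}\label{main}
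Let $2\le k\le n$, let $f\in C^{1,1}(\Omega)$ be positive, and let
$u\in C^0(\Omega)$ be an admissible viscosity solution of \eqref{eq}. Then the
following hold, where $c>0$ depends only on $n$ and $k$.

{\rm (i)} The function $1/\dist(\cdot,\Sigma)$ is locally integrable in
$\Omega$, and $\Hh^{n-1}(\Sigma)=0$.

{\rm (ii)} We have $u\in W^{2,1}_{\rm loc}(\Omega)$ and
$|D^2u|\log(2+|D^2u|)\in L^1_{\rm loc}(\Omega)$.

{\rm (iii)} If $x_0\in\Sigma$ and $B_R=B_R(x_0)\Subset\Omega$, then
\begin{equation}\label{lower}
\Hh^{n-k+1}(\Sigma\cap B_R)\ge cR^{n-k+1}.
\end{equation}

{\rm (iv)} If $u\in W^{2,k(k-1)/2}_{\rm loc}(\Omega)$, then $\Sigma$ is empty.
More precisely, for every ball as in {\rm (iii)},
\begin{equation}\label{weak}
\limsup_{t\to\infty}\ t^{q-1}\int_{B_R}(\Delta u-t)^+\,dx
\ \ge\ c\,\big(\inf_{B_R}f\big)^{(k-1)/2}R^n .
\end{equation}
\end{Theorem}

\begin{remark}
The dimensions and Sobolev exponents are optimal for all $3\le k\le n$. A convex
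solution of $\det D^2u=f$ in $k$ variables solves \eqref{eq} when regarded as a
function of $n$ variables. Pogorelov's example
\[
u=(1+x_k^2)(x_1^2+\dots+x_{k-1}^2)^{1-1/k}
\]
thus solves \eqref{eq} near the origin, with $f$ smooth and positive. Its
singular set is a plane of dimension $n-k+1$. The left side of \eqref{weak} is
finite, and $u\in W^{2,p}$ for all $p<q$. Likewise, for each $\epsilon>0$,
Mooney's examples \cite{M15,M15b} give solutions with $f=1$ which are not in
$W^{2,1+\epsilon}_{\rm loc}$ and whose singular sets have dimension greater
than $n-1-\epsilon$.
\end{remark}

\begin{remark}
For $3\le k<n$, the best previous Sobolev criterion known to us is that of Urbas
\cite{U00,U01}, who proved regularity for $u\in W^{2,p}$ with $p>k(n-1)/2$. The
exponent in (iv) does not depend on the dimension. For instance, it equals $3$
when $k=3$. Concerning the size of $\Sigma$, Savin's theorem \cite{Sav} gives
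Lebesgue measure zero once $u$ is known to be twice differentiable almost
everywhere; see \cite{CT,SY}. We know of no earlier bound for the dimension of
$\Sigma$, and of no $W^{2,1}$ theorem, for general admissible solutions in this
range of $k$.

For $k=n$, the bound \eqref{lower} follows from Caffarelli's localization
theorem \cite{Caf}. The Sobolev criterion is due to Urbas \cite{U88} and, at the
endpoint, to Collins and Mooney \cite{CM}. Mooney \cite{M15,M15b} proved that
strict convexity fails only on an $\Hh^{n-1}$-null set. Using \cite{DF}, he also
proved that $D^2u\in L\log^\epsilon L$ for some $\epsilon>0$. His results allow
measurable $f$, which we do not consider.
\end{remark}

\begin{remark}
When $k=2$, assertions (i) and (iii) together force $\Sigma$ to be empty. Hence
Theorem \ref{main} contains the interior regularity of the quadratic Hessian
equation in all dimensions. That case is not new. After the work of Warren and
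Yuan \cite{WY} for $n=3$ and of Shankar and Yuan \cite{SY} for $n=4$, it was
settled by Li and Wu \cite{LW}; see \cite{CZZ,Lyu} for less regular $f$. We do
not use these results.
\end{remark}

\begin{remark}
No boundary condition enters Theorem \ref{main}. It therefore applies to weak
solutions of oblique problems for \eqref{eq}, in the sense of \cite{JT3}, on
arbitrary domains. It shows how much of the interior regularity in \cite{JT3}
remains when $A=0$. Other regular matrices $A$ are not treated here.
\end{remark}

The paper is arranged as follows.

In Section \ref{S2} we deduce from the Pogorelov type estimate of Chou and Wang
\cite{CW} a maximum principle on the singular set itself, Theorem \ref{mp}. Its
test functions need to be admissible only on $\Sigma$. Proving regularity by
constructing a barrier for the estimate of \cite{CW} is an established method;
see in particular Mooney \cite{M21,M25}.

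In Section \ref{S3} we compare $u$ with the solution of a Dirichlet problem with
smaller right hand side. The difference is Lipschitz and vanishes on $\Sigma$,
while Moser's logarithmic test function shows that its reciprocal is integrable.
This gives (i) and (ii).

In Section \ref{S4} we construct barriers on sets of small $m$-dimensional
content, by solving Monge--Ampère equations on the coordinate $m$-planes. This
is a lower dimensional form of Aleksandrov's maximum principle, and the
resulting bound resembles the dimension estimates for measures in \cite{ADHR}.
The barriers give (iii) at once. For (iv) we add them to mollifications of $u$,
which were also used by Urbas \cite{U00}, and iterate in the manner of Krylov
and Safonov. We end with an interior a priori estimate and results on removable
sets and unique continuation.

\section{Local second derivative estimates and a maximum principle}\label{S2}

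We use the following standard properties of $S_k$; see \cite{CNS3,CW,TW}. The
cone $\bar\Gamma_k$ contains all nonnegative matrices, and
$\Gamma_k+\bar\Gamma_k\subset\Gamma_k$. The function $S_k^{1/k}$ is concave on
$\bar\Gamma_k$ and vanishes on $\partial\Gamma_k$. For $X\in\Gamma_k$ and
$l\le k$, the matrix $S_l^{ij}=\partial S_l/\partial X_{ij}$ is positive
definite, with trace $(n-l+1)S_{l-1}$, where $S_0=1$. Moreover
\begin{equation}\label{alg}
|X|\le\tr X,\qquad S_{k-1}(X)\le C(n,k)(\tr X)^{k-1}.
\end{equation}
For $w\in C^3$ we have $D_jS_l^{ij}(D^2w)=0$. Admissibility is a local property,
and it is preserved by convex combinations and by mollification.

The next lemma collects the results on classical solutions that we need. Part
(a) is from \cite{CNS1,CNS3}, part (b) is from \cite{T97} and
\cite[Section 3]{CW}, and part (c) is \cite[Theorem 4.1]{CW}.

\begin{Lemma}\label{known}
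{\rm (a)} Let $B$ be a ball, let $f\in C^\infty(\bar B)$ be positive, and let
$g\in C^\infty(\partial B)$. Then there is an admissible $u\in C^\infty(\bar B)$
with $S_k(D^2u)=f$ in $B$ and $u=g$ on $\partial B$.

{\rm (b)} Let $u\in C^3$ be an admissible solution of \eqref{eq} in $B_R(y)$.
Then $|Du(y)|$ is bounded in terms of $n$, $k$, $R$, $\sup|u|$ and
$\|f^{1/k}\|_{C^{0,1}}$. If $f$ is constant, then
$|Du(y)|\le C(n,k)R^{-1}\osc u$.

{\rm (c)} Let $U$ be a bounded open set and $u\in C^4(\bar U)$ an admissible
solution of \eqref{eq} in $U$, with $\inf_U f>0$. Let $w\in C^2(\bar U)$ be
admissible, with $w\le u$ on $\partial U$. Then
\[
\big((w-u)^+\big)^4|D^2u|\le C\quad\text{in }U,
\]
where $C$ depends only on $n$, $k$, a positive lower bound for $f$, and upper
bounds for $\|f\|_{C^{1,1}}$, $\sup_U(|Du|+|Dw|)$ and the diameter of $U$.
\end{Lemma}

In the rest of this section $u$ and $f$ are as in Theorem \ref{main}. Let
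$B\Subset\Omega$ be a ball. An \emph{approximating sequence} in $B$ is a
sequence of admissible functions $u_j\in C^4(B)$ which converges uniformly to
$u$, and for which the functions $f_j=S_k(D^2u_j)$ are bounded in
$C^{1,1}(\bar B)$ and have a common positive lower bound.

There is always such a sequence in $C^\infty(\bar B)$. Let $f_j$ be
mollifications of $f$, and apply Lemma \ref{known}(a) with smooth boundary
values converging uniformly to $u$. Concavity and homogeneity give
\[
S_k^{1/k}(X+2\epsilon I)\ge S_k^{1/k}(X)+2\epsilon
\quad\text{for }X\in\bar\Gamma_k,\ \epsilon>0 .
\]
So if $2\epsilon>\sup_B|f_j^{1/k}-f^{1/k}|$, the definition of viscosity
solution shows that $u-u_j+\epsilon|x|^2$ has no interior maximum and
$u-u_j-\epsilon|x|^2$ has no interior minimum. Hence $u_j\to u$ uniformly.

If $D^2u_j$ is bounded on an open set, then it stays in a compact subset of
$\Gamma_k$ there. By the Evans--Krylov estimate \cite[Theorem 17.14]{GT}, that
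open set does not meet $\Sigma$.

\begin{Lemma}\label{crit}
Let $B\Subset\Omega$ be a ball and $x_0\in B$. Suppose that $w\in C^0(\bar B)$
is admissible in $B$, with $w\le u$ on $\partial B$ and $w(x_0)>u(x_0)$. Then
for every approximating sequence in $B$, the Hessians $D^2u_j$ are uniformly
bounded near $x_0$. In particular $x_0\notin\Sigma$.
\end{Lemma}

\begin{proof}
Put $4a=w(x_0)-u(x_0)$, and choose a ball $B'\Subset B$ containing $x_0$ with
$w<u+a$ on $\partial B'$. Fix a mollification $\tilde w$ of $w$ with
$|\tilde w-w|<a/2$ on $\bar B'$. For large $j$ we have $\tilde w-2a\le u_j$ on
$\partial B'$, and $\tilde w-2a\ge u_j+a$ in a fixed neighbourhood of $x_0$. The
gradients $Du_j$ are bounded on $B'$ by Lemma \ref{known}(b). Now apply Lemma
\ref{known}(c).
\end{proof}

Away from $\Sigma$ the Hessian of $u$ lies in the open cone $\Gamma_k$. This
allows a barrier to be cut off there, and leads to the following principle.

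\begin{Theorem}\label{mp}
Let $x_0\in\Sigma$, and let $w$ be $C^2$ near $x_0$. If the restriction of $w-u$
to $\Sigma$ has a local maximum at $x_0$, then $D^2w(x_0)\notin\Gamma_k$.
\end{Theorem}

\begin{proof}
Suppose that $D^2w(x_0)\in\Gamma_k$. Subtract from $w$ a small multiple of
$|x-x_0|^2$ and add a suitable constant. For a small ball $B\Subset\Omega$
centred at $x_0$, we then have
\[
D^2w\in\Gamma_k\ \text{ on }\bar B,\qquad w(x_0)>u(x_0),\qquad
w<u\ \text{ on }\Sigma\cap\partial B .
\]
The compact sets $K=\Sigma\cap\bar B$ and $K'=\partial B\cap\{w\ge u\}$ are
disjoint. Choose a smooth function $\chi$, with $0\le\chi\le1$, which equals $1$
on an open set $V\supset K$ and vanishes on $K'$. For $0<\epsilon<1$ set
\[
w_\epsilon=u+\epsilon\chi(w-u).
\]
In $B\cap V$ this is a convex combination of $u$ and $w$, so it is admissible.
Near the compact set $\bar B\setminus V$, the function $u$ is $C^2$ and
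$D^2u\in\Gamma_k$, because $f>0$. Hence $D^2w_\epsilon\in\Gamma_k$ near that set
when $\epsilon$ is small. Thus $w_\epsilon$ is admissible in $B$. It also
satisfies $w_\epsilon\le u$ on $\partial B$ and $w_\epsilon(x_0)>u(x_0)$. Lemma
\ref{crit} gives $x_0\notin\Sigma$, a contradiction.
\end{proof}

\begin{remark}
Theorem \ref{mp} remains true with $w$ in place of $w-u$. To see this, apply it
to $N(w-\epsilon|x-x_0|^2)$ with $\epsilon$ small and $N$ large. Two geometric
facts follow.

First, if $\Omega$ is bounded, then $\Sigma$ lies in the convex hull of
$\bar\Sigma\cap\partial\Omega$. Here one takes $w$ to be a linear function plus
$\epsilon|x|^2$.

Second, wherever $\Sigma$ is a $C^2$ submanifold of the least possible dimension
$m$, it is a minimal submanifold. Otherwise we could write it locally as
$\{x''=g(x')\}$, where $x'\in\R^m$, $x''\in\R^{k-1}$, $g(0)=0$, $Dg(0)=0$ and
$\Delta g^1(0)>0$. The function $w=g^1(x')-x''_1+N|x''-g(x')|^2$ vanishes on
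$\Sigma$, and $D^2w(0)={\rm diag}(D^2g^1(0),2NI_{k-1})$ belongs to $\Gamma_k$
for large $N$.
\end{remark}

\section{Integral estimates}\label{S3}

In this section we prove an a priori estimate for smooth solutions and then pass
to the limit. From now on, balls with no indicated centre are centred at the
origin.

\begin{Lemma}\label{int}
Let $u\in C^\infty(\bar B_2)$ be an admissible solution of \eqref{eq} in $B_2$,
with $f\ge f_0>0$. Then there is a positive function $\psi\in C^\infty(B_1)$
such that
\begin{equation}\label{psi1}
\psi+|D\psi|\le C,\qquad |D^2u|\le C\psi^{-12}\qquad\text{in }B_{3/4},
\end{equation}
and
\begin{equation}\label{psi2}
\int_{B_{1/2}}\frac{dx}{\psi}
+\int_{B_{1/2}}|D^2u|\log(2+|D^2u|)\,dx\le C .
\end{equation}
The constant $C$ depends only on $n$, $k$, $f_0$, $\|f\|_{C^{1,1}(\bar B_2)}$
and $\sup_{B_2}|u|$.
\end{Lemma}

\begin{proof}
By Lemma \ref{known}(b), $|u|+|Du|\le L$ on $\bar B_1$, where $L\ge1$ depends
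only on the stated quantities. Let $v\in C^\infty(\bar B_1)$ be the admissible
solution of
\[
S_k(D^2v)=f_0/2\ \text{ in }B_1,\qquad v=u\ \text{ on }\partial B_1,
\]
and put $\psi=v-u$. At an interior minimum of $\psi$ we would have
$S_k(D^2v)\ge f_0$. Hence $\psi>0$ in $B_1$.

We begin with the pointwise bounds. For $y\in\partial B_1$, the concave function
$u(y)+L\sqrt{2(1-x\cdot y)}$ equals $u(y)+L|x-y|$ on $\partial B_1$. It
therefore dominates the subharmonic function $v$ in $B_1$. Choosing $y$ with
$x\cdot y=|x|$, and then applying Lemma \ref{known}(b) to $v$, we get
\begin{equation}\label{vb}
\psi(x)\le3L\sqrt{1-|x|},\qquad |Dv(x)|\le\frac{C}{1-|x|}.
\end{equation}
This gives the first bound in \eqref{psi1}. For the second, fix $x\in B_1$ and
put
\[
b=\psi(x)/2,\qquad \theta=(b/3L)^2<1,\qquad U=\{\psi>b\}.
\]
By \eqref{vb} we have $\dist(U,\partial B_1)\ge\theta$, and so $\theta|Dv|\le C$
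in $U$. The function
\[
w=(1-\theta)u+\theta v-\theta b
\]
is admissible, equals $u$ on $\partial U$, and satisfies $|Dw|\le C$ in $U$.
Since $(w-u)(x)=\theta b$, Lemma \ref{known}(c) gives
$(\theta b)^4|D^2u(x)|\le C$. This completes the proof of \eqref{psi1}.

Next let $u_t=(1-t)u+tv$, and define
\[
a^{ij}=\int_0^1S_k^{ij}(D^2u_t)\,dt .
\]
This matrix is positive definite and divergence free, and
\begin{equation}\label{lin}
a^{ij}D_{ij}\psi=S_k(D^2v)-S_k(D^2u)\le-f_0/2 .
\end{equation}
For $0\le\zeta\in C_0^\infty(B_1)$ and $1\le l\le k-1$, two integrations by
parts give
\[
l\int\zeta\,S_l(D^2u_t)=\int u_t\,S_l^{ij}(D^2u_t)D_{ij}\zeta
\le C\sup|D^2\zeta|\int_{{\rm supp}\,\zeta}S_{l-1}(D^2u_t).
\]
As in \cite{TW}, induction on $l$ over nested balls now yields
\begin{equation}\label{mass}
\int_{B_{3/4}}\tr(a^{ij})=m\int_0^1\!\!\int_{B_{3/4}}S_{k-1}(D^2u_t)\le C .
\end{equation}
Fix $\eta\in C_0^\infty(B_{3/4})$ with $\eta=1$ on $B_{1/2}$. Multiply
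\eqref{lin} by $\eta^2/\psi$ and integrate by parts. By Cauchy's inequality and
\eqref{mass},
\begin{equation}\label{log}
\begin{split}
\frac{f_0}2\int\frac{\eta^2}{\psi}
&\le\int a^{ij}\Big(\frac{2\eta\,D_i\eta\,D_j\psi}{\psi}
-\frac{\eta^2D_i\psi\,D_j\psi}{\psi^2}\Big)\\
&\le\int a^{ij}D_i\eta\,D_j\eta\le C .
\end{split}
\end{equation}
This bounds the first integral in \eqref{psi2}.

Finally let $\ell=\log(9L/\psi)$. Then $\ell\ge1$ and $\ell^2\le C/\psi$, and
\eqref{psi1} gives $\log(2+|D^2u|)\le C\ell$ in $B_{3/4}$. Since $Du$ and
$D\psi$ are bounded there,
\[
\int\eta^2\ell\,\Delta u
=\int\eta^2\frac{Du\cdot D\psi}{\psi}-2\int\eta\,\ell\,Du\cdot D\eta
\le C\int\frac{\eta^2}{\psi}+C\le C .
\]
As $|D^2u|\le\Delta u$ by \eqref{alg}, the second integral in \eqref{psi2} is
bounded as well.
\end{proof}

\begin{Theorem}\label{upper}
Let $u$ and $f$ be as in Theorem \ref{main}, with $\bar B_2\subset\Omega$. Then
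$u\in W^{2,1}(B_{1/2})$, $\Hh^{n-1}(\Sigma\cap B_{1/4})=0$, and
\[
\int_{B_{1/2}}\frac{dx}{\dist(x,\Sigma)}
+\int_{B_{1/2}}|D^2u|\log(2+|D^2u|)\,dx\le C,
\]
where $C$ depends on the same quantities as in Lemma \ref{int}.
\end{Theorem}

\begin{proof}
Take a smooth approximating sequence $u_j$ in $B_2$, and let $\psi_j$ be given
by Lemma \ref{int}. By \eqref{psi2} the Hessians $D^2u_j$ are uniformly
integrable on $B_{1/2}$, so a subsequence converges weakly in $L^1$. Thus
$u\in W^{2,1}(B_{1/2})$, and the bound for the second integral follows by lower
semicontinuity.

By \eqref{psi1}, a subsequence of $\psi_j$ converges uniformly on $B_{3/4}$ to a
Lipschitz function $\psi\ge0$. Near any point where $\psi>0$, the corresponding
Hessians $D^2u_j$ are bounded. Hence $\psi=0$ on $\Sigma\cap B_{3/4}$. It
follows that $\psi\le Cd$ in $B_{1/2}$, where $d=\dist(\cdot,\Sigma)$. Fatou's
lemma and \eqref{psi2} now bound the first integral.

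In particular $\Sigma\cap B_{1/2}$ has Lebesgue measure zero, and so
\[
\frac{|\{d<r\}\cap B_{1/2}|}{r}\le\int_{\{d<r\}\cap B_{1/2}}\frac{dx}{d}\to0
\qquad\text{as }r\to0 .
\]
A maximal disjoint family of balls of radius $r$ centred on $\Sigma\cap B_{1/4}$
therefore has $o(r^{1-n})$ members. The doubled balls cover
$\Sigma\cap B_{1/4}$, so this set is $\Hh^{n-1}$-null.
\end{proof}

\section{Barriers and regularity}\label{S4}

In this section $u$ and $f$ are again as in Theorem \ref{main}. Unless otherwise
stated, constants depend only on $n$ and $k$. We use the Hausdorff content
\[
\Hh^m_\infty(E)=\inf\Big\{\sum_ir_i^m:\ E\subset\bigcup_iB_{r_i}(x_i)\Big\},
\]
which is countably subadditive and satisfies $\Hh^m_\infty\le C\Hh^m$. The
volume of the unit ball in $\R^l$ is denoted by $\omega_l$.

\begin{Lemma}\label{barrier}
There is a constant $\delta>0$ with the following property. Let
$E\subset\bar B_\rho(y)$ be compact, with $\Hh^m_\infty(E)\le\delta\rho^m$. Then
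there is a convex function $\phi\in C^\infty(B_{2\rho}(y))$ such that
\[
-\rho^2/4\le\phi\le0\ \text{ in }B_{2\rho}(y),\qquad
D^2\phi-2I\in\Gamma_k\ \text{ on }E .
\]
\end{Lemma}

\begin{proof}
By scaling we may take $y=0$ and $\rho=1$. For each subset
$\alpha\subset\{1,\dots,n\}$ with $m$ elements, let $\pi_\alpha:\R^n\to\R^m$ be
the corresponding coordinate projection. The compact set $\pi_\alpha E$ has
Lebesgue measure at most $\omega_m\delta$. Let $B'$ be the ball of radius $2$
about the origin in $\R^m$. We can choose a positive
$g_\alpha\in C^\infty(\bar B')$ with
\[
g_\alpha\ge1\ \text{ on }\pi_\alpha E,\qquad
\int_{B'}g_\alpha\le2\omega_m\delta .
\]
Let $\phi_\alpha\in C^\infty(\bar B')$ be the convex solution of
$\det D^2\phi_\alpha=g_\alpha$ with zero boundary values; see \cite{CNS1}. Its
gradient image contains the ball of radius $\sup|\phi_\alpha|/4$ about the
origin. Hence
\begin{equation}\label{alek}
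-4(2\delta)^{1/m}\le\phi_\alpha\le0 .
\end{equation}
The function $\Phi=\sum_\alpha\phi_\alpha\circ\pi_\alpha$ is smooth and convex
in $B_2$.

Fix $x\in E$, and let $\lambda_1\ge\dots\ge\lambda_n\ge0$ be the eigenvalues of
$D^2\Phi(x)$. Let $P$ be the orthogonal projection, of rank $m$, onto the span
of orthonormal eigenvectors for $\lambda_k,\dots,\lambda_n$. Its principal
$m\times m$ submatrices $P_\alpha$ are nonnegative, and
$\sum_\alpha\det P_\alpha=S_m(P)=1$. By the arithmetic-geometric mean
inequality,
\[
\begin{split}
m\lambda_k\ge\tr\big(PD^2\Phi(x)\big)
&=\sum_\alpha\tr\big(P_\alpha D^2\phi_\alpha(\pi_\alpha x)\big)\\
&\ge m\sum_\alpha(\det P_\alpha)^{1/m}\ge m .
\end{split}
\]
Thus $D^2\Phi(x)\ge I-P$. The projection $I-P$ has rank only $k-1$, but
$\lambda_k\ge1$ gives more: we have $D^2\Phi(x)\ge Q$, where $Q$ is the
projection of rank $k$ associated with $\lambda_1,\dots,\lambda_k$. Since
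$Q\in\Gamma_k$ and $\Gamma_k$ is open, there is a constant $N=N(n,k)$ with
$NQ-2I\in\Gamma_k$. We take $\phi=N\Phi$. By \eqref{alek}, $\phi\ge-1/4$ when
$\delta$ is small.
\end{proof}

Combining this barrier with Theorem \ref{mp} gives a growth lemma on $\Sigma$,
in which a set of small content may be disregarded.

\begin{Lemma}\label{growth}
Let $y\in\Sigma$, $B=B_\rho(y)\Subset\Omega$ and $a>0$, and let
$w\in C^2(\bar B)$ be admissible. Let $E\subset\bar B$ be compact, with
$\Hh^m_\infty(E)\le\delta\rho^m$. Suppose that at each
$x\in(\Sigma\cap B)\setminus E$, either
\begin{equation}\label{alt}
D^2w(x)-2aI\in\Gamma_k\qquad\text{or}\qquad
(w-u)(x)<(w-u)(y)-\tfrac14a\rho^2 .
\end{equation}
Then there is a point $z\in\Sigma\cap\partial B$ with
\[
(w-u)(z)\ge(w-u)(y)+\tfrac34a\rho^2 .
\]
\end{Lemma}

\begin{proof}
Take $\phi$ from Lemma \ref{barrier} and put $W=w+a(\phi-|x-y|^2)$. Let $z$ be a
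maximum point of $W-u$ on $\Sigma\cap\bar B$. Comparing with the value at $y$,
we find
\begin{equation}\label{cmp}
(w-u)(z)-a|z-y|^2\ge(w-u)(y)-\tfrac14a\rho^2 .
\end{equation}
Suppose that $z\in B$. If $z\in E$, then $D^2W=D^2w+a(D^2\phi-2I)\in\Gamma_k$ at
$z$. If $z\notin E$, then \eqref{cmp} excludes the second alternative in
\eqref{alt}, and so $D^2W=(D^2w-2aI)+aD^2\phi\in\Gamma_k$ at $z$. Both cases
contradict Theorem \ref{mp}. Hence $|z-y|=\rho$, and \eqref{cmp} is the required
inequality.
\end{proof}

We come to the regularity criterion behind assertion (iv). By Theorem
\ref{upper} and scaling, $u\in W^{2,1}_{\rm loc}(\Omega)$ and $\Sigma$ has
measure zero. For $B_s(x)\Subset\Omega$ define
\[
M_s(x)=\frac{s^{2/k}}{\omega_ns^n}\int_{B_s(x)}\Delta u ,
\]
which is a nonnegative continuous function of $x$.

\begin{Theorem}\label{eps}
There are positive constants $\theta_0$ and $\epsilon_0$ with the following
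property. Let $\bar B_1\subset\Omega$ and $f\ge1$ in $B_1$. Suppose that for some
$r\in(0,1/4)$,
\begin{equation}\label{hyp}
\Hh^m_\infty\big(\{x\in\bar B_{3/4}:M_s(x)\ge\theta\}\big)
\le\epsilon_0\theta^{-q}
\end{equation}
whenever $0<s\le r$ and $\theta\ge\theta_0$. Then $0\notin\Sigma$.
\end{Theorem}

\begin{proof}
Suppose that $0\in\Sigma$. Let $w$ be the mollification of $u$ at scale $r$,
formed with a fixed nonnegative radial kernel supported in the unit ball. On
$\bar B_{3/4}$ set
\[
g=w-u,\qquad h=r^{2-2/k}.
\]
The function $g$ is continuous, and it is nonnegative because $u$ is
subharmonic. We shall show that it is unbounded.

\emph{Step 1: the mollification.}
Almost everywhere in $B_1$, the Hessian $D^2u$ lies in the closed convex set
$\{X\in\Gamma_k:S_k(X)\ge1\}$. Hence so does $D^2w$, at every point of
$\bar B_{3/4}$. At a point where $M_r<1$ we have $\Delta w\le Cr^{-2/k}$. At
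such a point, as long as $t\ge0$ and $D^2w-tI\in\Gamma_k$, we obtain from
\eqref{alg}
\[
-\frac{d}{dt}S_k(D^2w-tI)=mS_{k-1}(D^2w-tI)\le C(\Delta w)^{k-1}\le\frac Ch .
\]
Since $S_k$ vanishes on $\partial\Gamma_k$, there is a constant
$\sigma=\sigma(n,k)\in(0,1)$ such that
\begin{equation}\label{margin}
D^2w-2\sigma hI\in\Gamma_k\qquad\text{wherever }M_r<1 .
\end{equation}
We now fix $\theta_0=2^{-n-6}\sigma$.

\emph{Step 2: the level sets of $g$.}
Put $s_j=2^{-j}r$. The mean of $u$ over $\partial B_s(x)$ tends to $u(x)$ as
$s\to0$, and its derivative in $s$ is $n^{-1}s^{1-2/k}M_s(x)$. Since
$\Delta u\ge0$ and $2-2/k\ge1$, it follows that
\[
g(x)\le\frac1n\int_0^rs^{1-2/k}M_s(x)\,ds
\le2^nh\sum_{j\ge0}2^{-j}M_{s_j}(x).
\]
If $g(x)\ge\theta h$, then $M_{s_j}(x)\ge2^{-n-2}2^{j/2}\theta$ for some $j$,
because $\sum_{j\ge0}2^{-j/2}<4$. Summing \eqref{hyp} over $j$ gives
\begin{equation}\label{level}
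\Hh^m_\infty\big(\{x\in\bar B_{3/4}:g(x)\ge\theta h\}\big)
\le C_1\epsilon_0\theta^{-q}\qquad\text{for all }\theta\ge\sigma/16,
\end{equation}
with $C_1=C_1(n,k)$.

\emph{Step 3: iteration on $\Sigma$.}
For $j\ge1$ define $\theta_j$ and $\rho_j$ by
\[
\theta_j=2^j\sigma/16,\qquad \delta\rho_j^m=C_1\epsilon_0(\theta_j/2)^{-q}.
\]
We fix $\epsilon_0\le2^{-m}\delta$ so small that $\sum_j\rho_j\le1/4$. We claim
that there are points $x_j\in\Sigma$ with
\begin{equation}\label{seq}
|x_j|\le\tfrac12+\sum_{i<j}\rho_i,\qquad g(x_j)\ge\theta_jh .
\end{equation}

To find $x_1$, apply Lemma \ref{growth} with
\[
y=0,\qquad\rho=\tfrac12,\qquad a=\sigma h,\qquad
E=\bar B_{1/2}\cap\{M_r\ge1\}.
\]
Its hypotheses hold by \eqref{hyp} and \eqref{margin}. We obtain
$x_1\in\Sigma\cap\partial B_{1/2}$ with $g(x_1)\ge3\sigma h/16\ge\theta_1h$.

Given $x_j$, apply Lemma \ref{growth} with
\[
y=x_j,\qquad\rho=\rho_j,\qquad a=\frac{2\theta_jh}{\rho_j^2},\qquad
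E=\bar B_{\rho_j}(x_j)\cap\{g\ge\theta_jh/2\}.
\]
The ball lies in $\bar B_{3/4}$, and $\Hh^m_\infty(E)\le\delta\rho_j^m$ by
\eqref{level}. At points of the ball outside $E$,
\[
g<\theta_jh/2\le g(x_j)-\tfrac14a\rho_j^2,
\]
which is the second alternative in \eqref{alt}. We obtain
$x_{j+1}\in\Sigma\cap\partial B_{\rho_j}(x_j)$ with
\[
g(x_{j+1})\ge g(x_j)+\tfrac32\theta_jh\ge\theta_{j+1}h .
\]
This proves \eqref{seq}. Thus the continuous function $g$ is unbounded on
$\bar B_{3/4}$, a contradiction.
\end{proof}

\begin{remark}
If $u\in C^1$, the divergence theorem gives
$M_s(x)\le Cs^{2/k-1}\osc_{B_s(x)}Du$. So for $k\ge3$, Theorem \ref{eps} also
shows that $\Sigma$ is empty when $Du$ has modulus of continuity $o(s^{1-2/k})$.
This is an endpoint form of the result of Urbas \cite{U00} for
$u\in C^{1,\alpha}$ with $\alpha>1-2/k$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
Assertions (i) and (ii) follow from Theorem \ref{upper} by scaling and covering.

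For (iii), let $\rho=R/2$ and $E=\Sigma\cap\bar B_\rho(x_0)$. If
$\Hh^m_\infty(E)\le\delta\rho^m$, then Lemma \ref{growth} applies with $y=x_0$,
$w=0$ and any $a>0$, since \eqref{alt} is not required at any point. Letting
$a\to\infty$ contradicts the boundedness of $u$ on $\bar B_\rho(x_0)$. Hence
$\Hh^m_\infty(E)>\delta\rho^m$, which implies \eqref{lower}.

For (iv), replace $u$ by $R^{-2}(\inf_{B_R}f)^{-1/k}u(x_0+Rx)$. This reduces
\eqref{weak} to the case $x_0=0$, $R=1$ and $\inf_{B_1}f=1$. Suppose that the
left side of \eqref{weak} is less than $c$. Then there is $t_0>0$ such that
\[
\int_{B_1}(\Delta u-t)^+\le c\,t^{1-q}\qquad\text{for all }t\ge t_0 .
\]
Choose $r<1/4$ with $\theta_0r^{-2/k}\ge2t_0$. Given $s\le r$ and
$\theta\ge\theta_0$, put $t=\theta s^{-2/k}/2\ge t_0$. Take a maximal disjoint
family of balls of radius $s$ with centres in
$\bar B_{3/4}\cap\{M_s\ge\theta\}$, and let $N$ be their number. The mean of
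$\Delta u$ over each ball is at least $2t$, so the integral of $(\Delta u-t)^+$
over it is at least $t\omega_ns^n$. Since $n-2q/k=m$, we obtain
\[
N\le\frac{c\,t^{-q}}{\omega_ns^n}=\frac{2^qc}{\omega_n}\,\theta^{-q}s^{-m}.
\]
The doubled balls cover $\bar B_{3/4}\cap\{M_s\ge\theta\}$. Therefore
\eqref{hyp} holds provided $c\le2^{-q-m}\omega_n\epsilon_0$, and Theorem
\ref{eps} contradicts $0\in\Sigma$. This proves \eqref{weak}.

Finally, if $u\in W^{2,q}_{\rm loc}(\Omega)$, then
\[
t^{q-1}\int_{B_R}(\Delta u-t)^+
\le\int_{B_R\cap\{\Delta u>t\}}(\Delta u)^q\to0\qquad\text{as }t\to\infty .
\]
So \eqref{weak} fails on every ball, and $\Sigma$ is empty.
\end{proof}

Assertion (iv) has an a priori form, which involves only the critical norm.

\begin{Corollary}
Let $u\in C^4(B_1)$ be an admissible solution of \eqref{eq} in $B_1$, with
$\inf f>0$. Then
\[
\sup_{B_{1/2}}|D^2u|\le C,
\]
where $C$ depends only on $n$, $k$, $\inf f$, $\|f\|_{C^{1,1}}$, $\sup|u|$ and
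$\|\Delta u\|_{L^{k(k-1)/2}(B_1)}$. When $k=2$, the last quantity may be
omitted.
\end{Corollary}

\begin{proof}
Otherwise there are solutions $u_j$, with these quantities uniformly controlled,
and points $x_j\to x_0\in\bar B_{1/2}$ with $|D^2u_j(x_j)|\to\infty$. By Lemma
\ref{known}(b), a subsequence converges locally uniformly to an admissible
viscosity solution $u$, whose right hand side is positive and $C^{1,1}$. We have
$u\in W^{2,q}_{\rm loc}(B_1)$, by \eqref{alg} and weak compactness if $k\ge3$,
and by Theorem \ref{main}(ii) if $k=2$. Hence $u\in C^2(B_1)$. For small
$\epsilon>0$, the function $w=u+\epsilon(\frac1{16}-|x-x_0|^2)$ is then
admissible in $B_{1/4}(x_0)$. Lemma \ref{crit} bounds $D^2u_j$ near $x_0$, a
contradiction.
\end{proof}

The two bounds for $\Sigma$ have the following consequences. For $k=n$, the
second of them and the argument for it are due to Mooney \cite{M15}.

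\begin{Corollary}
Let $u$ and $f$ be as in Theorem \ref{main}.

{\rm (i)} If $u$ is $C^2$ outside a relatively closed set of zero
$\Hh^{n-k+1}$ measure, then $u\in C^{3,\alpha}(\Omega)$ for all $\alpha<1$.

{\rm (ii)} If another admissible viscosity solution $\tilde u$ of \eqref{eq}
agrees with $u$ on a nonempty open set, then $\tilde u=u$ in $\Omega$.
\end{Corollary}

\begin{proof}
The first assertion is immediate from \eqref{lower}. For the second, the union
of the two singular sets is relatively closed and $\Hh^{n-1}$-null. Its
complement in $\Omega$ is therefore connected and dense. There $\tilde u-u$
satisfies a homogeneous linear elliptic equation with $C^1$ coefficients,
defined as in \eqref{lin}. It vanishes identically by the unique continuation
theorem of \cite{AKS}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKS} N. Aronszajn, A. Krzywicki and J. Szarski, A unique continuation
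theorem for exterior differential forms on Riemannian manifolds, Ark. Mat. 4
(1962), 417--453.

\bibitem{ADHR} A. Arroyo-Rabasa, G. De Philippis, J. Hirsch and F. Rindler,
Dimensional estimates and rectifiability for measures satisfying linear PDE
constraints, Geom. Funct. Anal. 29 (2019), 639--658.

\bibitem{Caf} L. Caffarelli, A localization property of viscosity solutions to
the Monge--Amp\`ere equation and their strict convexity, Ann. of Math. 131
(1990), 129--134.

\bibitem{CNS1} L. Caffarelli, L. Nirenberg and J. Spruck, The Dirichlet problem
for nonlinear second order elliptic equations I, Comm. Pure Appl. Math. 37
(1984), 369--402.

\bibitem{CNS3} L. Caffarelli, L. Nirenberg and J. Spruck, The Dirichlet problem
for nonlinear second order elliptic equations III, Acta Math. 155 (1985),
261--301.

\bibitem{CT} N. Chaudhuri and N. S. Trudinger, An Alexsandrov type theorem for
$k$-convex functions, Bull. Austral. Math. Soc. 71 (2005), 305--314.

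\bibitem{CZZ} R. Chen, X. Zhou and R. Zhu, Interior $C^{2,\alpha}$ regularity
for the quadratic Hessian equation, arXiv:2608.29484.

\bibitem{CW} K.-S. Chou and X.-J. Wang, A variational theory of the Hessian
equation, Comm. Pure Appl. Math. 54 (2001), 1029--1064.

\bibitem{CM} T. Collins and C. Mooney, Dimension of the minimum set for the real
and complex Monge--Amp\`ere equations in critical Sobolev spaces, Anal. PDE 10
(2017), 2031--2041.

\bibitem{DF} G. De Philippis and A. Figalli, $W^{2,1}$ regularity for solutions
of the Monge--Amp\`ere equation, Invent. Math. 192 (2013), 55--69.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, Elliptic partial differential
equations of second order, Springer, Berlin, 2001.

\bibitem{JT1} F. Jiang and N. S. Trudinger, Oblique boundary value problems for
augmented Hessian equations I, Bull. Math. Sci. 8 (2018), 353--411.

\bibitem{JT3} F. Jiang and N. S. Trudinger, Oblique boundary value problems for
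augmented Hessian equations III, Comm. Partial Differential Equations 44 (2019),
708--748.

\bibitem{LW} Z. Li and K. Wu, Interior Hessian estimates for the quadratic
Hessian equation, arXiv:2608.23233.

\bibitem{Lyu} Y. Lyu, Interior $W^{2,p}$ regularity for the sigma-2 equation,
arXiv:2609.08297.

\bibitem{M15} C. Mooney, Partial regularity for singular solutions to the
Monge--Amp\`ere equation, Comm. Pure Appl. Math. 68 (2015), 1066--1084.

\bibitem{M15b} C. Mooney, $W^{2,1}$ estimate for singular solutions to the
Monge--Amp\`ere equation, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 14 (2015),
1283--1303.

\bibitem{M21} C. Mooney, Strict 2-convexity of convex solutions to the quadratic
Hessian equation, Proc. Amer. Math. Soc. 149 (2021), 2473--2477.

\bibitem{M25} C. Mooney, Remarks on the quadratic Hessian equation, preprint,
2025.

\bibitem{Pog} A. V. Pogorelov, The Minkowski multidimensional problem, Wiley,
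New York, 1978.

\bibitem{Sav} O. Savin, Small perturbation solutions for elliptic equations,
Comm. Partial Differential Equations 32 (2007), 557--578.

\bibitem{SY} R. Shankar and Y. Yuan, Hessian estimates for the sigma-2 equation
in dimension four, Ann. of Math. 201 (2025), 489--513.

\bibitem{T97} N. S. Trudinger, Weak solutions of Hessian equations, Comm.
Partial Differential Equations 22 (1997), 1251--1261.

\bibitem{TW} N. S. Trudinger and X.-J. Wang, Hessian measures I, Topol. Methods
Nonlinear Anal. 10 (1997), 225--239; II, Ann. of Math. 150 (1999), 579--604.

\bibitem{U88} J. Urbas, Regularity of generalized solutions of Monge--Amp\`ere
equations, Math. Z. 197 (1988), 365--393.

\bibitem{U90} J. Urbas, On the existence of nonclassical solutions for two
classes of fully nonlinear elliptic equations, Indiana Univ. Math. J. 39 (1990),
355--382.

\bibitem{U00} J. Urbas, Some interior regularity results for solutions of
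Hessian equations, Calc. Var. Partial Differential Equations 11 (2000), 1--31.

\bibitem{U01} J. Urbas, An interior second derivative bound for solutions of
Hessian equations, Calc. Var. Partial Differential Equations 12 (2001),
417--431.

\bibitem{WY} M. Warren and Y. Yuan, Hessian estimates for the sigma-2 equation
in dimension 3, Comm. Pure Appl. Math. 62 (2009), 305--321.

\end{thebibliography}

\end{document}
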